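\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\newtheorem{thm}{Theorem}[section]
\newtheorem{rem}[thm]{Remark}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\numberwithin{equation}{section}
\begin{document}
\title[Multilinear sublevel sets]{Power bounds for multilinear sublevel sets associated to arbitrary linear maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when the sets $\{|P-\sum_j g_j\circ\pi_j|\le\e\}$ have measure $O(\e^\delta)$ uniformly in the measurable functions $g_j$. Here $P$ is a polynomial and the $\pi_j$ are linear maps, with no restriction on their number, ranks or relative position. In particular, the bound holds for every nondegenerate $P$ when the maps have rational or algebraic entries, which answers a question of Christ. For such maps we also characterize the power bound for linear systems with real analytic coefficients. The proofs replace the multidimensional Szemer\'edi theorem by an elimination scheme on the faces of a simplex.
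\end{abstract}

\maketitle

\section{Introduction}\label{s1}
Let $\pi_j:\R^d\to\R^{d_j}$, $1\le j\le n$, be surjective linear maps, let $P$ be a real polynomial on $\R^d$, and let $B$ be a ball. This paper is about the multilinear sublevel sets
\begin{equation}\label{E}
E_\e:=\Big\{x\in B:\ \Big|P(x)-\sum_{j=1}^n g_j(\pi_jx)\Big|\le\e\Big\}
\end{equation}
and the existence of constants $C,\delta>0$ such that
\begin{equation}\label{power}
|E_\e|\le C\e^\delta\quad\text{for all $\e>0$ and all measurable $g_j:\R^{d_j}\to\R$.}
\end{equation}
One calls $P$ \emph{degenerate} if $P=\sum_jp_j\circ\pi_j$ with polynomials $p_j$. Following Christ \cite{C11}, a \emph{finite witness} for $P$ consists of points $s_1,\dots,s_N\in\R^d$ and real weights $c_1,\dots,c_N$ such that
\begin{equation}\label{wit}
\sum_{a:\ \pi_js_a=y}c_a=0\quad\text{for all $j$ and $y$}
\end{equation}
and $\sum_ac_aP(s_a)\ne0$. We fix a norm on the polynomials of degree at most $D$, and write $\|P\|_{\rm nd}$ for the distance from $P$ to the degenerate ones.
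\vskip.1in
The main theorem is the following.
\begin{thm}\label{t1}
Let $P$ have degree at most $D$.

{\rm(i)} The bound (\ref{power}) holds for some $C,\delta>0$ if and only if $P$ has a finite witness.

{\rm(ii)} If the matrices of the $\pi_j$ have algebraic entries, then every nondegenerate $P$ satisfies
$$|E_\e|\le C\big(\e/\|P\|_{\rm nd}\big)^\delta,$$
where $C,\delta>0$ depend only on the maps $\pi_j$, on $B$ and on $D$.
\end{thm}
The second theorem allows systems and variable coefficients. Given real analytic functions $b_{\mu j}$ on an open set $\Omega\subset\R^d$, put
$$L_\mu g(x):=\sum_{j=1}^nb_{\mu j}(x)g_j(\pi_jx),\qquad 1\le\mu\le M.$$
\begin{thm}\label{t2}
If the matrices of the $\pi_j$ have algebraic entries, the following are equivalent.

{\rm(a)} Whenever real analytic $g_j$ solve $L_1g=\dots=L_Mg=0$ near a point of $\Omega$, the function $g_1\circ\pi_1$ vanishes near that point.

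{\rm(b)} For every compact $K\subset\Omega$ there are $C,\delta>0$ such that, for all $\e>0$ and all measurable $g_j$,
$$\big|\{x\in K:\ \max_\mu|L_\mu g(x)|\le\e,\ |g_1(\pi_1x)|\ge1\}\big|\le C\e^\delta.$$
\end{thm}
\begin{rem}\label{r1}
The maps may be repeated, and $d_j=0$ is allowed. Taking $d_1=0$ and $g_1=1$ in Theorem \ref{t2}, one obtains (\ref{power}), for maps with algebraic entries, whenever $P$ is real analytic near $\overline B$ and is not a sum of analytic functions of the $\pi_jx$ on any open set.

For a concrete case of Theorem \ref{t1}, let $x$ range over the $2\times2$ matrices, let $P=\det x$, and take any finite family of maps $x\mapsto xv$ and $x\mapsto w^Tx$ with nonzero $v,w\in\Q^2$. The operator $\p_{11}\p_{22}-\p_{12}\p_{21}$ shows that $P$ is nondegenerate.
\end{rem}

\subsection{Historical background}
The bound (\ref{power}) is the sublevel set form of the question, raised by Christ, Li, Tao and Thiele \cite{CLTT}, whether nondegeneracy forces power decay of
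\begin{equation}\label{osc}
\int e^{i\lambda P(x)}\prod_{j=1}^nf_j(\pi_jx)\,\eta(x)\,dx
\end{equation}
uniformly in $\|f_j\|_\infty\le1$. Such decay implies (\ref{power}). We divide the earlier work into two groups.
\vskip.1in
\underline{The constant coefficient case}\ \ \
Carbery, Christ and Wright \cite{CCW} obtained sublevel set bounds from a lower bound on a single mixed derivative. In \cite{CLTT}, decay of (\ref{osc}) was proved when all $d_j=d-1$, and for fewer than $2d$ linear forms in general position. Further cases are due to Christ \cite{C11b}, Christ and Oliveira e Silva \cite{CO}, and Dong, Maldague and Villano \cite{DMV}. Each of them restricts the maps or the phase.

The closest result to ours is that of Christ \cite{C11}. He showed that a nondegenerate polynomial has a finite witness if the maps are rationally commensurate, that is, rational in suitable coordinates. From the multidimensional Szemer\'edi theorem he then deduced $|E_\e|\le\Theta(\e)$ with $\Theta(\e)\to0$, and he asked whether $\Theta$ can be taken to be a power. Theorem \ref{t1}(ii) shows that it can. (The arXiv version of \cite{CLTT} states (\ref{power}) for all nondegenerate $P$. The argument there takes a difference operator of order $D$ to annihilate, at the origin, homogeneous polynomials of higher degree, which it need not do. The statement is treated as open in \cite{C11}.)

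In additive combinatorics, Manners \cite{Ma} proved polynomial bounds for the true complexity of systems of scalar linear forms. That theory concerns control by Gowers norms. No such control is available once $\ker\pi_i+\ker\pi_j\ne\R^d$ for some $i\neq j$, since an arbitrary function can then be added to $g_i$ and subtracted from $g_j$. This happens in the example of Remark \ref{r1}.
\vskip.1in
\underline{The variable coefficient case}\ \ \
Sublevel set estimates in which unknown measurable functions multiply known smooth ones are the source of the decay in the work of Lie \cite{L19} and Wan \cite{Wan} on variable curves, of Christ, Durcik and Roos \cite{CDR} on trilinear smoothing, and of Hsu and Lie \cite{HL1,HL2} on Carleson--Radon transforms. These papers treat particular relations. Hypothesis (a) is modelled on the main hypothesis of Christ \cite{C22}, who worked in the plane under additional assumptions, with three analytic maps or with any number of linear ones. Nonlinear maps are outside the scope of Theorem \ref{t2}.

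\subsection{Motivations}
A related sublevel set bound is the $\e$-improving estimate of Wan \cite[Lemma 3.3]{Wan}, which develops an argument of \cite{L19}. It concerns a relation involving $\sum_ka_k(x)F(x+l)^{\alpha_k}$, where the $a_k$ are merely measurable. Wan intersects many copies of the bad set, so that the relation holds on a product configuration. He then compares two points, expands the known factors, and eliminates the increments of the $a_k$ as if they were new unknowns. In effect a measurable relation is differentiated, and the cost in measure is only a power.

We show that this can be done for arbitrary linear relations. The obstacle is that the configurations needed for the elimination are no longer products. The natural ones are the copies $\{x+ts_a\}_a$ of a witness, but by Behrend's construction \cite{Be} a set of measure $\e^{o(1)}$ may avoid all of those with $|t|\ge\e^c$. We therefore never look for such a copy inside the set.

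\subsection{Outline of the proof and comments}
There are three steps.
\begin{itemize}
\item We lift the witness to the vertices of a simplex and write one copy of the relation for each vertex. Each unknown function is attached to a face and is constant in the directions of that face.
\item The edges at one vertex are linearly independent, so the relation at that vertex can be used on a product configuration. This expresses the function on a face through known functions and functions on larger faces. After finitely many rounds no unknown is left.
\item For Theorem \ref{t2}, the same elimination produces bases adapted to the faces. From these we build a formal Taylor expansion of a measurable approximate solution.
\end{itemize}
The lifting appears in \cite[Section 3]{C11}. Invariant objects indexed by the faces of a simplex, and their relative independence, are familiar from the work of Tao \cite{Tao} and Austin \cite{Au} on hypergraph removal and multiple recurrence. Lemma \ref{l61} is a linear-algebraic analogue of that independence.
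\vskip.1in
{\bf Organization of the paper}\ \
Section \ref{s2} reduces the upper bounds in Theorem \ref{t1} to Theorem \ref{t3}. Two auxiliary lemmas are proved in Section \ref{s3}, and Theorem \ref{t3} in Section \ref{s4}. Section \ref{s5} shows that a witness is necessary. Section \ref{s6} proves Theorem \ref{t2}, apart from one lemma left to Section \ref{s7}. Section \ref{s8} returns to oscillatory integrals. The Appendix states the classical results that we quote.
\vskip.1in
{\bf Notations}\ \
We write $[N]=\{1,\dots,N\}$, and $e_a$ for the standard basis vectors. Lebesgue measure is $|E|$ and cardinality is $\sharp E$. The constants in $\lesssim$ and $O(\cdot)$ never depend on $\e$ or on the measurable functions. Since the $\pi_j$ are surjective, we may and do take all sets and functions to be Borel. A function $f$ is \emph{$H$-invariant} if $f(\cdot+h)=f$ for all $h\in H$.

\section{The reduction of Theorem \ref{t1}}\label{s2}
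By duality in finite dimensions, $P$ has no finite witness exactly when
\begin{equation}\label{nowit}
\text{on every finite set, $P=\textstyle\sum_jG_j\circ\pi_j$ for some functions $G_j$.}
\end{equation}

\subsection{First reduction of Theorem \ref{t1}}
We claim that both upper bounds in Theorem \ref{t1} follow from the estimate
\begin{equation}\label{goal}
|E_\e|^{\gamma}\,\Big|\sum_ac_aP(s_a)\Big|\lesssim\e
\end{equation}
for each fixed family $(s_a,c_a)$ satisfying (\ref{wit}), where $\gamma>0$ and the implicit constant are uniform over $P$ of degree at most $D$. For (i) this is clear.

For (ii), take the points $s_a$ and the linear forms $c_a(v)$ of Lemma \ref{l32} below, and put $\Delta_vf(x):=\sum_ac_a(v)f(x+s_a)$. On polynomials, $\Delta_v$ equals $v\cdot\nabla$ plus derivatives of higher order. Suppose that $P$ has no finite witness and has leading homogeneous part $P_k$ of degree $k\ge1$. Applying (\ref{nowit}) to the set of sums of $k$ of the points $s_a$, we get
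$$k!\,P_k(v)=\Delta_v^kP(0)=\sum_j\Delta_v^k(G_j\circ\pi_j)(0).$$
The $j$th term is a polynomial in the linear forms $\sum_{a:\pi_js_a=y}c_a(v)$. These vanish on $\ker\pi_j$, so the term is a polynomial in $\pi_jv$. Thus $P_k$ is degenerate, and $P-P_k$ again has no finite witness. By induction on the degree, $P$ is degenerate.

Consequently the functionals $P\mapsto\sum_ac_aP(s_a)$ subject to (\ref{wit}) separate the points of the finite-dimensional space of polynomials of degree at most $D$ modulo degenerate ones. The maximum of the absolute values of finitely many of them is then comparable to $\|P\|_{\rm nd}$, and (ii) follows from (\ref{goal}).

\subsection{Second reduction of Theorem \ref{t1}}
For nonempty $I\subset[N]$ let
$$H_I:={\rm span}\{e_a-e_b:\ a,b\in I\}\subset\R^N.$$
A family of real functions $f_{a,I}$ on $\R^N$, indexed by $a\in I\subset[N]$, is \emph{balanced} if each $f_{a,I}$ is $H_I$-invariant and $\sum_{a\in I}f_{a,I}=0$ for each $I$.

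\begin{thm}\label{t3}
Let $R\ge1$, let $Q_1,\dots,Q_N$ be polynomials of degree at most $D$ on $\R^N$, and let $(f_{a,I})$ be balanced. Suppose that on a set $E\subset[-R,R]^N$ of positive measure
\begin{equation}\label{sys}
\Big|Q_a-\sum_{I\ni a}f_{a,I}\Big|\le\e\qquad(1\le a\le N).
\end{equation}
Then, with $\kappa=2^{N^22^N}$,
$$|E|^{\kappa D}\,\Big|\sum_aQ_a(e_a)\Big|\lesssim_{N,D,R}\e.$$
\end{thm}

Let us deduce (\ref{goal}). After adding points of weight zero, the map $\sigma X:=\sum_aX_as_a$ sends $\R^N$ onto $\R^d$. For $R$ large enough, $E:=\sigma^{-1}(E_\e)\cap[-R,R]^N$ satisfies $|E|\gtrsim|E_\e|$. Call $I$ a \emph{$j$-class} if it is a nonempty fibre of $a\mapsto\pi_js_a$. In that case $g_j\circ\pi_j\sigma$ is $H_I$-invariant. Put
$$Q_a:=c_aP\circ\sigma,\qquad f_{a,I}:=c_a\sum_{j:\ I\text{ is a $j$-class}}g_j\circ\pi_j\sigma .$$
This family is balanced by (\ref{wit}). Each $a$ lies in exactly one $j$-class for each $j$, so (\ref{sys}) holds on $E$ with $\e\max_a|c_a|$ in place of $\e$. As $Q_a(e_a)=c_aP(s_a)$, Theorem \ref{t3} gives (\ref{goal}).

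\section{Auxiliary consequences}\label{s3}
Fix $a\in[N]$. The \emph{coordinates adapted to $a$} are $\Sigma:=\sum_bX_b$ and $X_b$, $b\ne a$. This change of variables preserves measure, and the direction of the new coordinate $X_b$ is $e_b-e_a$. Hence, for $I\ni a$,
\begin{equation}\label{adapt}
\text{$f$ is $H_I$-invariant}\iff\text{$f$ does not depend on $X_b$ for $b\in I\setminus\{a\}$.}
\end{equation}
For $z=(z_b)_{b\ne a}$ and $J\subset[N]\setminus\{a\}$, let
$$\rho_JX:=X+\sum_{b\in J}(z_b-X_b)(e_b-e_a).$$
In adapted coordinates, $\rho_J$ replaces $X_b$ by $z_b$ for $b\in J$ and changes nothing else. The following standard count of boxes (compare \cite{CCW}) takes the place of the intersection lemma in \cite{L19,Wan}.

\begin{lemma}\label{l31}
For $E\subset[-R,R]^N$ and $a\in[N]$ there is $z$ such that
$$E':=\{X:\ \rho_JX\in E\ \text{for all}\ J\subset[N]\setminus\{a\}\}\subset E$$
satisfies $|E'|\gtrsim_{N,R}|E|^{2^{N-1}}$.
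\end{lemma}
\begin{proof}
Let $E_\Sigma\subset[-R,R]^{N-1}$ be the slice of $E$ at a given value of $\Sigma$. One application of the Cauchy--Schwarz inequality in each variable $X_b$, $b\ne a$, gives
$$\iint\prod_J1_E(\rho_JX)\,\prod_{b\ne a}dX_b\,dz_b\gtrsim|E_\Sigma|^{2^{N-1}}.$$
Integrate over $|\Sigma|\le NR$, use H\"older's inequality, and choose $z\in[-R,R]^{N-1}$ for which the integral in $X$ is at least its average.
\end{proof}

The next lemma provides a finite difference version of $v\cdot\nabla$ which is linear in $v$ and respects every $\pi_j$. It is the only place where arithmetic enters the upper bounds.

\begin{lemma}\label{l32}
If the $\pi_j$ have algebraic entries, there are points $s_1,\dots,s_N\in\R^d$ and linear forms $c_1,\dots,c_N$ on $\R^d$ such that
\begin{equation}\label{c1}
\sum_ac_a(v)=0,\qquad\sum_ac_a(v)s_a=v\qquad(v\in\R^d)
\end{equation}
and, for all $j$ and $y$,
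\begin{equation}\label{c2}
\sum_{a:\ \pi_js_a=y}c_a(v)=0\qquad(v\in\ker\pi_j).
\end{equation}
\end{lemma}
\begin{proof}
Let $F\subset\R$ be a number field containing the entries, and let $\Gamma\subset F^d$ be the group of vectors whose coordinates are algebraic integers. Put
$$\Gamma_j:=\Gamma\cap\ker\pi_j,\qquad U:=\Gamma\otimes_\Z\R=(F\otimes_\Q\R)^d.$$
The algebra $F\otimes_\Q\R$ is a product of fields, and multiplication $F\otimes_\Q\R\to\R$ is the projection onto one factor. The inclusion of that factor defines a linear map $\iota:\R^d\to U$. It is a right inverse of the natural map $U\to\R^d$, and it commutes with matrices over $F$. Therefore
\begin{equation}\label{iota}
\iota(\ker\pi_j)\subset\ker(\pi_j\otimes1)=\Gamma_j\otimes\R.
\end{equation}

Let $\Lambda=\R[\Gamma]$ be the group ring, which is Noetherian. Let $\mathfrak m$ and $\mathfrak I_j$ be the ideals generated by the elements $[s]-1$ with $s\in\Gamma$ and $s\in\Gamma_j$, respectively. The substitution $[s]\mapsto\exp(s)$ identifies the $\mathfrak m$-adic completion $\widehat\Lambda$ with the completed symmetric algebra of $U$. Since $\exp(s)-1$ is $s$ times a unit, $\mathfrak I_j\widehat\Lambda$ contains $\Gamma_j\otimes\R$.

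Let $\mathcal M$ be the kernel of the $\Lambda$-linear map
$${\rm Hom}_\R(\R^d,\Lambda)\longrightarrow\bigoplus_j{\rm Hom}_\R(\ker\pi_j,\Lambda/\mathfrak I_j).$$
Completion is exact on finitely generated modules over a Noetherian ring \cite[Proposition 10.12]{AM}. So (\ref{iota}) shows that $\iota$ belongs to the completion of $\mathcal M$, and some $c\in\mathcal M$ agrees with $\iota$ modulo $\mathfrak m^2\widehat\Lambda$. Write $c(v)=\sum_ac_a(v)[s_a]$. The constant and linear terms of the congruence give (\ref{c1}), after applying the natural map $U\to\R^d$. The coefficients of an element of $\mathfrak I_j$ sum to zero on each fibre of $\pi_j$, which gives (\ref{c2}).
\end{proof}

\section{Proof of Theorem \ref{t3}: elimination on the simplex}\label{s4}
List the nonempty subsets of $[N]$ in order of increasing size. We remove the functions attached to them in this order. Let $I$ be the current set, so that $f_{a,I'}=0$ for all earlier $I'$, and in particular for all $I'\subsetneq I$. Fix $a_0\in I$.

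\subsection{The relation at one vertex}
Let $a\in I\setminus\{a_0\}$. Take $z$ and $E'$ from Lemma \ref{l31}, and put $I_a:=I\setminus\{a\}$. For $X\in E'$, evaluate the $a$th inequality in (\ref{sys}) at the points $\rho_{I_a\cup J}X$, $J\subset[N]\setminus I$, and add with signs $(-1)^{\sharp J}$.

If $a\in I'\not\subset I$, there is $b\in I'\setminus I$. By (\ref{adapt}), $f_{a,I'}$ does not depend on $X_b$, so its terms cancel in pairs. Also $f_{a,I}\circ\rho_{I_a\cup J}=f_{a,I}\circ\rho_J$. We obtain
\begin{equation}\label{one}
\Big|f_{a,I}-p_a-\sum_{I'\supsetneq I}h_{a,I'}\Big|\le2^N\e\quad\text{on }E',
\end{equation}
where
$$p_a:=\sum_{J\subset[N]\setminus I}(-1)^{\sharp J}Q_a\circ\rho_{I_a\cup J},\qquad h_{a,I\cup J}:=-(-1)^{\sharp J}f_{a,I}\circ\rho_J .$$
By (\ref{adapt}), $p_a$ is an $H_I$-invariant polynomial of degree at most $D$, and $h_{a,I'}$ is $H_{I'}$-invariant.

Replace $E$ by $E'$ and do the same for the next $a$. In the end (\ref{one}) holds on one set for all $a\in I\setminus\{a_0\}$.

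\subsection{Removing the face $I$}
Define
$$p_{a_0}:=-\sum_{a\in I\setminus\{a_0\}}p_a,\qquad h_{a_0,I'}:=-\sum_{a\in I\setminus\{a_0\}}h_{a,I'}.$$
Since $\sum_{a\in I}f_{a,I}=0$, the inequality (\ref{one}) holds for $a=a_0$ as well, with $N2^N\e$ on the right. For every $a\in I$ we now make the replacements
$$Q_a\to Q_a-p_a,\qquad f_{a,I}\to0,\qquad f_{a,I'}\to f_{a,I'}+h_{a,I'}\quad(I'\supsetneq I).$$
The new family is balanced, it vanishes on $I$ and on all earlier sets, and it satisfies (\ref{sys}) on the new set with $(1+N2^N)\e$ in place of $\e$. Moreover the number $\sum_aQ_a(e_a)$ is unchanged, because $H_I$-invariance gives
$$\sum_{a\in I}p_a(e_a)=\sum_{a\in I}p_a(e_{a_0})=0.$$

\subsection{Conclusion}
After the last set $I=[N]$, all the $f_{a,I}$ vanish. Lemma \ref{l31} has been used at most $N2^N$ times. We are left with polynomials $Q_a^*$ of degree at most $D$ and a set $E^*\subset[-R,R]^N$ such that, in terms of the original data,
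$$|E^*|\gtrsim|E|^\kappa,\qquad\sup_{E^*}|Q_a^*|\lesssim\e,\qquad\sum_aQ_a^*(e_a)=\sum_aQ_a(e_a).$$
Lemma \ref{remez} gives $|Q_a^*(e_a)|\lesssim\e|E|^{-\kappa D}$. This proves Theorem \ref{t3}, and with it the upper bounds in Theorem \ref{t1}. \qed

\section{Proof of Theorem \ref{t1}: necessity of a finite witness}\label{s5}
Assume (\ref{nowit}) and fix $\tau>0$. We construct sublevel sets of measure $\gtrsim\e^{2\tau d}$ for arbitrarily small $\e$, which rules out (\ref{power}). For rational maps Christ \cite{C11} did this by thickening a lattice. In general we need a substitute for the lattice.

Let $\Gamma_r\subset\R$ be the additive group generated by $1$ and all products of at most $r$ entries of the $\pi_j$. It is free, and its rank $k_r$ grows at most polynomially in $r$. Hence $k_{r+1}<(1+\tau)k_r$ for some $r$. Let $S$ consist of the elements of $\Gamma_r$ whose coordinates in a fixed basis lie in $[-T,T]$. Let $S'\subset\Gamma_{r+1}$ consist of $S$ and all coordinates of the points of the sets $\pi_j(S^d)$. Then $\sharp S'\lesssim T^{k_{r+1}}$, so we can fix $T\ge1$ with
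$$\sharp S'\le(\sharp S)^{1+\tau}.$$

Let $m$ be large, put $\e:=m^{-3}(\sharp S')^{-m}$, and choose $\xi$ uniformly at random in $[0,m^{-2}]^m$. Call $w\in(S')^m$ \emph{isolated} if $|\xi\cdot(w-w')|>\e$ for every other $w'\in(S')^m$. For given $w'$ this inequality fails with probability $O(m^2\e)$, with a constant independent of $m$. Thus $w$ is isolated with probability $1-O(1/m)$.

If $W$ is a $d\times m$ matrix with entries in $S$, the rows of $W$ and of all the $\pi_jW$ lie in $(S')^m$. We can therefore fix $\xi$ so that, for at least half of the matrices $W$, all these rows are isolated. Let $Y$ be the set of the corresponding points $x_0+W\xi$, where $x_0$ is the centre of $B$. Then $\sharp Y\ge\frac12(\sharp S)^{md}$, the set $Y$ lies within $O(1/m)$ of $x_0$, and $Y$ and all the sets $\pi_jY$ are $\e$-separated.

Apply (\ref{nowit}) to $Y$. Define $g_j$ to be $G_j(y)$ on the ball of radius $\e/3$ about each $y\in\pi_jY$, and zero elsewhere. Since $P$ is Lipschitz on $B$, the set $E_\e$ contains the $c\e$-neighbourhood of $Y$ for a fixed $c>0$. Using $\e\le(\sharp S)^{-m}$, we conclude that
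$$|E_\e|\gtrsim(\sharp S)^{md}\e^d\ge m^{-3d}(\sharp S)^{-\tau md}\gtrsim\e^{2\tau d}.$$
The proof of Theorem \ref{t1} is complete. \qed

\section{Proof of Theorem \ref{t2}: differentiating a measurable relation}\label{s6}
If (a) fails, a large multiple of an analytic solution violates (b). So we assume that (a) holds and (b) fails, and derive a contradiction.

\subsection{The reduction to a formal statement}
Since (b) fails, there are $\e_\nu\to0$, functions $g_j^\nu$ and subsets of $K$ of measure at least $\e_\nu^{o(1)}$ on which
\begin{equation}\label{bad}
\max_\mu|L_\mu g^\nu|\le\e_\nu,\qquad|g_1^\nu\circ\pi_1|\ge1.
\end{equation}
Restrict each set to a suitable cube of side $1/\log(1/\e_\nu)$ and pass to a subsequence. The sets then shrink to a point, which we take to be the origin. Let $\cK$ be the field of quotients of real analytic functions on a ball in $\Omega$ centred there.

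Consider the system
$$\sum_jb_{\mu j}u_j=0,\qquad v\cdot\nabla u_j=0\quad(v\text{ in a basis of }\ker\pi_j).$$
By (a) and Theorem \ref{janet}, $u_1$ is a $\cK$-linear combination of derivatives of the left sides, of order at most some $m\ge1$. This is a linear identity in the symbols $\p^\alpha u_j$. Substituting $\p_y^\alpha G_j(0)$ for these symbols gives the following statement, in which $b(x+y)$ stands for the Taylor series in $y$.
\vskip.05in
$(*)$\ \emph{Let $A$ be a vector space over $\cK$, and let $G_j(y)$ be a polynomial in $\pi_jy$ with coefficients in $A$. If $\sum_jb_{\mu j}(x+y)G_j(y)$ has no terms of degree at most $m$ for each $\mu$, then $G_1(0)=0$.}
\vskip.05in
Take $s_a$ and $c_a$ from Lemma \ref{l32}. For $X=(X_{i,a})\in\R^{mN}$, $i\in[m]$, $a\in[N]$, put $\sigma X:=\sum_{i,a}X_{i,a}s_a$. This map is onto $\R^d$ by (\ref{c1}).

A \emph{large sequence} $E$ is a sequence of sets $E_\nu\subset\R^{mN}\times\R^p$, indexed by infinitely many $\nu$, which shrink to the origin and satisfy $|E_\nu|\ge\e_\nu^{o(1)}$. The last $p\ge0$ variables are called parameters. A \emph{refinement} of $E$ is a large sequence $E'$, indexed by a subsequence and possibly with more parameters, such that $E'_\nu$ projects into $E_\nu$. Lift the sets in (\ref{bad}) by a right inverse of $\sigma$ and thicken them by $1/\log(1/\e_\nu)$ along $\ker\sigma$. This gives our initial large sequence, with $p=0$.

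From now on a \emph{function} is a sequence of Borel functions on $\R^{mN}\times\R^p$, regarded as independent of any parameters added later. Invariance under $H\subset\R^{mN}$ refers to translation in $X$ with the parameters fixed. We write $u_j:=(g_j^\nu\circ\pi_j\sigma)_\nu$.

Let $\mathcal R$ be the ring of real analytic germs at the origin of $\R^{mN}\times\R^p$, and $\cO$ its field of quotients. Let $\cO_H$ be the field of quotients of $H$-invariant germs. The functions, modulo those that are $O(\e_\nu)$ uniformly on $E_\nu$ as $\nu\to\infty$, form an $\mathcal R$-module. Let $A(E)$ be its tensor product with $\cO$. Thus
\begin{equation}\label{zero}
f=0\text{ in }A(E)\iff qf=O(\e_\nu)\text{ on $E_\nu$ for some nonzero }q\in\mathcal R.
\end{equation}
Linear relations in $A(E)$ persist under refinement. The map $b\mapsto b\circ\sigma$ embeds $\cK$ in $\cO$. For every refinement $E$ of the initial sequence,
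\begin{equation}\label{rel}
\sum_jb_{\mu j}u_j=0\quad\text{and}\quad u_1\ne0\quad\text{in }A(E).
\end{equation}
The first assertion is (\ref{bad}). If the second failed, (\ref{bad}) and (\ref{zero}) would give $q=O(\e_\nu)$ on $E_\nu$ with $q\neq0$, and $E$ would not be large by Lemma \ref{ana}.

Let $J\subset[m]$ be nonempty. A \emph{face} of $[N]^J$ is a nonempty product set $I=\prod_{i\in J}I_i$. Put
$$H_I:={\rm span}\{e_{i,a}-e_{i,b}:\ i\in J,\ a,b\in I_i\}.$$

\begin{lemma}\label{l61}
Fix $J$, a large sequence $E$ and a finite set $\cF$ of functions. There are a refinement $E'$ of $E$ and, for each face $I$ of $[N]^J$, a finite set $\cB_I$ of $H_I$-invariant functions with the following properties.

{\rm(1)} In $A(E')$, each $H_I$-invariant member of $\cF$ is an $\cO_{H_I}$-linear combination of members of the sets $\cB_{I'}$, $I'\supset I$.

{\rm(2)} For each $\ba\in[N]^J$ and each refinement $E''$ of $E'$, the disjoint union of the sets $\cB_I$, $I\ni\ba$, is linearly independent in $A(E'')$.
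\end{lemma}
We prove this lemma in Section \ref{s7}, and first use it to contradict $(*)$.

\subsection{Formal derivatives}
Apply Lemma \ref{l61} successively to all nonempty $J\subset[m]$, in order of decreasing size. At stage $J$, let $\cF=\cF^J$ consist of $u_1,\dots,u_n$ and the members of all sets $\cB_I$ found at earlier stages. Let $E$ be the final refinement, and let $A\subset A(E)$ be the $\cO$-span of the $u_j$ and of all the $\cB_I$. For $\ba\in[N]^J$, use (2) to extend $\bigcup_{I\ni\ba}\cB_I$ to a basis $\cB(\ba)$ of $A$.

For $J'\subset J$ write $\p_\ba^{J'}:=\prod_{i\in J'}\p/\p X_{i,a_i}$. We define $\R$-linear maps $T_\ba^J:A\to A$ by induction on $\sharp J$. Let $T^\varnothing$ be the identity, and put
\begin{equation}\label{T}
T_\ba^J\Big(\sum_{\beta\in\cB(\ba)}q_\beta\beta\Big):=\sum_{\beta\in\cB(\ba)}\ \sum_{J'\subsetneq J}\big(\p_\ba^{J\setminus J'}q_\beta\big)\,T_\ba^{J'}\beta ,
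\end{equation}
where $T_\ba^{J'}$ refers to the restriction of $\ba$ to $J'$. These maps have two properties.

First, they obey the Leibniz rule
\begin{equation}\label{leib}
T_\ba^J(qf)=\sum_{J'\subset J}\big(\p_\ba^{J\setminus J'}q\big)\,T_\ba^{J'}f\qquad(q\in\cO,\ f\in A).
\end{equation}
Indeed, $T_\ba^J\beta=0$ for $\beta\in\cB(\ba)$, so the term $J'=J$ may be included in (\ref{T}). For $f=\sum q_\beta\beta$, the left side of (\ref{leib}) is then
$$\sum_{J_1\sqcup J_2\sqcup J_3=J}\ \sum_\beta(\p_\ba^{J_1}q)(\p_\ba^{J_2}q_\beta)\,T_\ba^{J_3}\beta .$$
For fixed $J_1$ the remaining sum is $(\p_\ba^{J_1}q)\,T_\ba^{J\setminus J_1}f$, by (\ref{T}) if $J_1$ is empty and by induction otherwise.

Second, for every face $I$ of $[N]^J$,
\begin{equation}\label{comp}
\text{if $f\in\cF^J$ is $H_I$-invariant, then $T_\ba^Jf$ is the same for all $\ba\in I$.}
\end{equation}
To see this, take the expansion $f=\sum q_\beta\beta$ given by (1). It is the expansion of $f$ in $\cB(\ba)$ for every $\ba\in I$. As $q_\beta\in\cO_{H_I}$, the derivative $\p_\ba^{J\setminus J'}q_\beta$ does not depend on $\ba\in I$. For nonempty $J'\subsetneq J$, each $\beta$ that occurs belongs to $\cF^{J'}$ and is invariant under the subspace attached to the face $\prod_{i\in J'}I_i$. By induction $T_\ba^{J'}\beta$ does not depend on $\ba\in I$ either. Now (\ref{comp}) follows from (\ref{T}).

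\subsection{The Taylor expansion}
For $y\in\R^d$ put
$$D_y^Jf:=\sum_{\ba\in[N]^J}\Big(\prod_{i\in J}c_{a_i}(y)\Big)T_\ba^Jf,\qquad
\mathcal Tf(y):=\sum_{J\subset[m]}\frac{(m-\sharp J)!}{m!}\,D_y^Jf,$$
with $D_y^\varnothing f=f$. Then $\mathcal Tf$ is a polynomial in $y$ with coefficients in $A$, and $\mathcal Tf(0)=f$.

The set $[N]^J$ is partitioned into the faces $I$ whose factors $I_i$ are fibres of $a\mapsto\pi_js_a$. The function $u_j$ is $H_I$-invariant for each of them, so $T_\ba^Ju_j$ is constant on $I$ by (\ref{comp}). The total weight of $I$ in $D^J_y$ is $\prod_{i\in J}\sum_{a\in I_i}c_a(y)$, which is a polynomial in $\pi_jy$ by (\ref{c2}). Hence $G_j:=\mathcal Tu_j$ is a polynomial in $\pi_jy$.

On $\cK$, the operator $\p/\p X_{i,a}$ acts as $s_a\cdot\nabla$. So (\ref{leib}) and (\ref{c1}) give, for $b\in\cK$,
$$D_y^J(bf)=\sum_{J'\subset J}\big((y\cdot\nabla)^{\sharp J-\sharp J'}b\big)\,D_y^{J'}f .$$
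A set $J'$ of size $k$ lies in $\binom{m-k}{l}$ sets $J$ of size $k+l$. Therefore
$$\mathcal T(bf)(y)=\sum_{J'\subset[m]}\frac{(m-\sharp J')!}{m!}\Big(\sum_{l=0}^{m-\sharp J'}\frac{(y\cdot\nabla)^lb}{l!}\Big)D_y^{J'}f .$$
Since $D_y^{J'}f$ is homogeneous of degree $\sharp J'$, this agrees with $b(x+y)\,\mathcal Tf(y)$ up to degree $m$.

Applying $\mathcal T$ to the relations in (\ref{rel}), we see that the $G_j$ satisfy the hypothesis of $(*)$. Thus $u_1=G_1(0)=0$ in $A$, contrary to (\ref{rel}). This proves Theorem \ref{t2}. \qed

\section{Proof of Lemma \ref{l61}}\label{s7}
For each face $I$ we keep a finite list $\cF_I$, which at first consists of the $H_I$-invariant members of $\cF$. Say that a function is \emph{lower than $I$} if it is $H_{I'}$-invariant for some face $I'\supsetneq I$.

Treat the faces in order of increasing size. When $I$ is reached, choose $\cB_I\subset\cF_I$ of least cardinality with the following property: on some refinement of the current large sequence, every member of $\cF_I$ is an $\cO_{H_I}$-linear combination of members of $\cB_I$ and of finitely many functions lower than $I$. The full list has this property, so a choice exists. Pass to that refinement, and add each of the lower functions used to the list $\cF_{I'}$ of a corresponding face $I'\supsetneq I$.

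Let $E'$ be the sequence obtained after the last face. Since $\cO_{H_{I'}}\subset\cO_{H_I}$ for $I'\supset I$, downward induction on $I$ gives (1) for all members of $\cF_I$.

Suppose that (2) fails for $\ba$ and $E''$. By (\ref{zero}) there are germs $q_\beta\in\mathcal R$, not all zero, with
\begin{equation}\label{dep}
\sum_{I'\ni\ba}\ \sum_{\beta\in\cB_{I'}}q_\beta\beta=O(\e_\nu)\quad\text{on }E''_\nu .
\end{equation}
Let $I\ni\ba$ be a minimal face such that $q_{\beta_0}\ne0$ for some $\beta_0\in\cB_I$. In each block $i\in J$ use the coordinates adapted to $a_i$. As in (\ref{adapt}), for any face $I'\ni\ba$, invariance under $H_{I'}$ means independence of the variables $X_{i,b}$ with $i\in J$ and $b\in I'_i\setminus\{a_i\}$. Let $Y$ denote these variables for $I'=I$, and let $Z$ denote all the others, including the parameters. Put
$$\widetilde E_\nu:=\{(Y,Z,Y'):\ (Y,Z)\in E''_\nu,\ (Y',Z)\in E''_\nu\}.$$
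The Cauchy--Schwarz inequality gives $|\widetilde E_\nu|\gtrsim|E''_\nu|^2$. So $\widetilde E$ is a refinement of $E''$, with new parameters $Y'$. On it, (\ref{dep}) gives
\begin{equation}\label{dep2}
\sum_{I'\ni\ba}\ \sum_{\beta\in\cB_{I'}}q_\beta(Y',Z)\,\beta(Y',Z)=O(\e_\nu).
\end{equation}

The coefficients in (\ref{dep2}) do not depend on $Y$, so they lie in $\cO_{H_I}$, and the coefficient of $\beta_0$ is a nonzero germ. For $\beta\in\cB_I$ we have $\beta(Y',Z)=\beta(Y,Z)$. By the minimality of $I$, any other $\beta$ with a nonzero coefficient belongs to some $\cB_{I'}$ with $I'\not\subset I$. Then $\beta(Y',Z)$ is invariant under the subspace attached to the face $\prod_{i\in J}(I_i\cup I'_i)\supsetneq I$, so it is lower than $I$.

Hence, in $A(\widetilde E)$, the function $\beta_0$ is an $\cO_{H_I}$-linear combination of the other members of $\cB_I$ and of functions lower than $I$. Since $\widetilde E$ refines the sequence chosen together with $\cB_I$, the smaller set $\cB_I\setminus\{\beta_0\}$ also has the defining property of $\cB_I$. This contradiction proves (2). \qed

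\section{The related oscillatory integral}\label{s8}
Theorem \ref{t1} gives power decay of (\ref{osc}) in mean square when $f_j=e^{-i\lambda g_j}$. Let $P$ have a finite witness, let $\eta$ be bounded and supported in $B$, and put $\phi:=P-\sum_jg_j\circ\pi_j$. Then, uniformly in the measurable functions $g_j$,
\begin{equation}\label{mean}
\frac1T\int_{-T}^T\Big|\int e^{i\lambda\phi(x)}\eta(x)\,dx\Big|^2d\lambda\lesssim T^{-\delta}\qquad(T\ge1).
\end{equation}
Indeed, majorize $1_{[-1,1]}$ by an integrable function whose Fourier transform is supported in $[-1,1]$, and expand the square. The left side of (\ref{mean}) is then at most a constant times
$$\big|\{(x,x')\in B^2:\ |\phi(x)-\phi(x')|\le1/T\}\big|.$$
For fixed $x'$, absorb the constant $\phi(x')$ into $g_1$ and apply (\ref{power}).

In (\ref{mean}) the $g_j$ may depend on $T$ but not on $\lambda$. We do not prove decay of (\ref{osc}) for each individual $\lambda$, which is a stronger statement than (\ref{power}).

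\appendix
\section{}\label{app}
\begin{lemma}[\cite{BG}]\label{remez}
If $Q$ is a polynomial of degree at most $D$ and $E\subset[-R,R]^N$ has positive measure, then
$$\sup_{[-R,R]^N}|Q|\lesssim_{N,D,R}|E|^{-D}\sup_E|Q|.$$
\end{lemma}

\begin{lemma}[see \cite{CCW}]\label{ana}
If $q$ is a nonzero real analytic germ at the origin, there are a neighbourhood $V$ of the origin and $C,c>0$ such that $|\{X\in V:|q(X)|\le\e\}|\le C\e^c$ for all $\e>0$.
\end{lemma}
This is the one-dimensional sublevel set estimate, applied in a direction along which some derivative of $q$ is nonzero at the origin.

\begin{thm}[Riquier--Janet; see \cite{Ja} and {\cite[Chapter VIII]{Ri}}]\label{janet}
Consider finitely many homogeneous linear partial differential equations for $u_1,\dots,u_n$, with real analytic coefficients on a ball. Let $\cK$ be the field of quotients of real analytic functions on the ball. If $u_1=0$ for every real analytic solution on every open subset of the ball, then the symbol $u_1$ is a finite $\cK$-linear combination of the left sides of the equations and their derivatives.
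\end{thm}
We indicate how this form follows from the usual one. Janet's algorithm replaces the system by an equivalent passive orthonomic system over $\cK$. If $u_1$ is not a combination as stated, it reduces to a nonzero $\cK$-linear form in finitely many parametric derivatives. Choose a point where all the coefficients involved are regular and this form is nonzero. Riquier's existence theorem gives an analytic solution near that point, with those parametric derivatives prescribed at will and the others zero. For a suitable choice, $u_1\ne0$.

\begin{thebibliography}{99}

\bibitem{AM} M. Atiyah, I. Macdonald, Introduction to commutative algebra, Addison-Wesley, 1969.

\bibitem{Au} T. Austin, Deducing the multidimensional Szemer\'edi theorem from an infinitary removal lemma, {\it J. Anal. Math. \bf 111} (2010), 131-150.

\bibitem{Be} F. Beh rend, On sets of integers which contain no three terms in arithmetical progression, {\it Proc. Nat. Acad. Sci. U.S.A. \bf 32} (1946), 331-332.

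\bibitem{BG} Yu. Brudnyi, M. Ganzburg, On an extremal problem for polynomials in $n$ variables, {\it Math. USSR-Izv. \bf 7} (1973), 345-356.

\bibitem{CCW} A. Carbery, M. Christ, J. Wright, Multidimensional van der Corput and sublevel set estimates, {\it J. Amer. Math. Soc. \bf 12} (1999), 981-1015.

\bibitem{C11} M. Christ, Bounds for multilinear sublevel sets via Szemer\'edi's theorem, arXiv:1107.2350.

\bibitem{C11b} M. Christ, Multilinear oscillatory integrals via reduction of dimension, arXiv:1107.2352.

\bibitem{C22} M. Christ, A three term sublevel set inequality, arXiv preprint, 2022.

\bibitem{CDR} M. Christ, P. Durcik, J. Roos, Trilinear smoothing inequalities and a variant of the triangular Hilbert transform, {\it Adv. Math. \bf 390} (2021), Paper No. 107863.

\bibitem{CLTT} M. Christ, X. Li, T. Tao, C. Thiele, On multilinear oscillatory integrals, nonsingular and singular, {\it Duke Math. J. \bf 130} (2005), 321-351; arXiv:math/0311039.

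\bibitem{CO} M. Christ, D. Oliveira e Silva, On trilinear oscillatory integrals, {\it Rev. Mat. Iberoam. \bf 30} (2014), 667-684.

\bibitem{DMV} D. Dong, D. Maldague, D. Villano, Special cases of power decay in multilinear oscillatory integrals, arXiv:1904.05428.

\bibitem{HL1} M. Hsu, V. Lie, On a Carleson-Radon transform (the non-resonant setting), arXiv:2411.01660.

\bibitem{HL2} M. Hsu, V. Lie, On the resonant Carleson-Radon transform in all dimensions. The degree one resonant case, arXiv:2606.27219.

\bibitem{Ja} M. Janet, Le\c{c}ons sur les syst\`emes d'\'equations aux d\'eriv\'ees partielles, Gauthier-Villars, 1929.

\bibitem{L19} V. Lie, A unified approach to three themes in harmonic analysis (1st part), arXiv:1902.03807.

\bibitem{Ma} F. Manners, True complexity and iterated Cauchy--Schwarz, arXiv:2109.05731.

\bibitem{Ri} J. F. Ritt, Differential algebra, Amer. Math. Soc. Colloq. Publ. 33, 1950.

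\bibitem{Tao} T. Tao, A correspondence principle between (hyper)graph theory and probability theory, and the (hyper)graph removal lemma, {\it J. Anal. Math. \bf 103} (2007), 1-45.

\bibitem{Wan} R. Wan, $L^p$ estimates for Hilbert transform and maximal operator associated to variable polynomial, arXiv preprint, September 2022.

\end{thebibliography}
\end{document}
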